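\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ns}{{}^*}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{Szemer\'edi's theorem with gaps on a curve}
\author{Claude}
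\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq2$ and $p\in[1,\infty)\setminus\{1,\dots,k\}$. We prove that a measurable subset of $\R^d$ of positive upper Banach density contains a progression $x,x+y,\dots,x+ky$ with $\|y\|_p=\lambda$ for every sufficiently large $\lambda$. This solves a problem of Durcik and Kova\v{c} in the least possible dimension. More generally, for a wide class of real analytic families of configurations, we show that dense sets contain all large dilates unless the family satisfies a homogeneous polynomial identity. The main ingredient is an inverse theorem which shows that such families are governed by nilsequences, however many points and however few parameters they have.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Durcik and Kova\v{c} \cite[Problem 4]{DK} have asked whether a dense subset of Euclidean space contains long arithmetic progressions of every sufficiently large size, when the gap is measured in a suitable $\ell^p$-norm. Here $A\subset\R^d$ is \emph{dense} if it is measurable and
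\[
\limsup_{R\to\infty}\ \sup_{x\in\R^d}R^{-d}\,\bigl|A\cap(x+[0,R]^d)\bigr|>0.
\]
Dense planar sets realise all large Euclidean distances \cite{FKW,FM,Bourgain}, but the parallelogram law rules out the analogous statement for three-term progressions \cite{Bourgain}. Cook, Magyar and Pramanik \cite{CMP} recovered it in high dimensions for the $\ell^p$-norms with $p\in(1,\infty)\setminus\{2\}$. For progressions with $k+1$ terms one must exclude $p=1,\dots,k$; see \cite{DKR}. For the other finite exponents, and $d\geq2^{k+4}(k+1+p)$, it is shown in \cite{DK} that the gap lengths in a set $A\subset[0,1]^d$ fill an interval whose length is bounded below in terms of $|A|$. That paper leaves two questions open. Do all large gap lengths occur in dense sets when $k\geq3$, in some dimension? And in which dimensions does the interval exist? We answer both.

\begin{theorem}\label{main}
Let $k\geq2$, $d\geq2$ and $p\in[1,\infty)\setminus\{1,\dots,k\}$. For each dense $A\subset\R^d$ there exists $\lambda_0$ such that, whenever $\lambda\geq\lambda_0$, the set $A$ contains a progression
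\begin{equation}\label{AP}
x,\ x+y,\ \dots,\ x+ky\qquad\text{with }\|y\|_p=\lambda.
\end{equation}
Moreover, if $A\subset[0,1]^d$ has measure at least $\delta>0$, then $A$ contains \eqref{AP} for all $\lambda$ in an interval of length at least $c(\delta,k,p,d)>0$.
\end{theorem}

\begin{remark}
The set $\Z+[0,1/10]$ shows that one cannot take $d=1$. Unlike the high-dimensional argument of \cite{DK}, our proof gives no explicit value for $c(\delta,k,p,d)$.
\end{remark}

The proof uses little about progressions or about $\ell^p$-spheres. By a \emph{pattern} we mean a tuple $\gamma=(\gamma_0,\dots,\gamma_k)$, with $k\geq1$, of $\R^d$-valued maps which are real analytic on a connected neighbourhood of $[0,1]^m$. We call $\gamma$ \emph{separated} if for every $\xi\in\C^d\setminus\{0\}$ the functions $e^{\xi\cdot\gamma_0},\dots,e^{\xi\cdot\gamma_k}$ are linearly independent. For algebraic $\gamma$ this says only that no difference $\gamma_i-\gamma_j$ with $i\neq j$ is confined to an affine hyperplane (Lemma \ref{algebraic}). We call $\gamma$ \emph{obstructed} if there are real homogeneous polynomials $P_0,\dots,P_k$ of a common degree $r\geq1$, some possibly zero, such that
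\begin{equation}\label{obstruction}
\sum_{i=0}^kP_i(x+\gamma_i(t))=1\qquad\text{for all }x\text{ and }t.
\end{equation}
The parallelogram law gives such an identity for three-term progressions with gap on the unit circle.

\begin{theorem}\label{criterion}
For a separated pattern $\gamma$ in $\R^d$, where $d\geq1$, the following are equivalent.
\begin{enumerate}[(i)]
\item For every dense $A\subset\R^d$ and all sufficiently large $\lambda$, there exist $x\in\R^d$ and $t\in[0,1]^m$ with $x+\lambda\gamma_0(t),\dots,x+\lambda\gamma_k(t)\in A$.
\item The pattern $\gamma$ is not obstructed.
\end{enumerate}
\end{theorem}

In particular we determine the analytic curves and surfaces whose large dilates always contain the gap of a progression of given length (Corollary \ref{gaps}). Most of our effort goes into the following result.

\begin{theorem}[Inverse theorem for analytic patterns]\label{inverse}
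Let $\gamma$ be a separated pattern, $B\subset\R^d$ a cube and $\delta>0$. There exists $M$ with the following property. If $f_0,\dots,f_k$ are $1$-bounded measurable functions supported in $B$ and
\[
\biggl|\int_{\R^d}\int_{[0,1]^m}\prod_{i=0}^kf_i(x+\gamma_i(t))\dd t\dd x\biggr|\geq\delta,
\]
then for each $i$ there is a nilsequence $\psi$ of complexity at most $M$ with $|\int f_i\psi|\geq1/M$.
\end{theorem}

Such statements are normally proved by applying the Cauchy--Schwarz inequality until a Gowers norm appears. This succeeds for polynomial patterns, which are simplified by differencing, and it succeeds when there are many parameters. The closest earlier work, that of Magyar and Sun \cite{MS}, is of the second kind. They use Gowers norms and nilsequences to find all large dilates of a spherical configuration in sufficiently high dimension. (Nilsystems were brought to Euclidean density problems by Ziegler \cite{Ziegler}.) In the plane the gap in \eqref{AP} depends on one parameter, and not polynomially. We therefore proceed differently, by a continuity argument in which the scale of the structure is increased gradually.

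Several of our tools come from elsewhere. We use the inverse theorem of Green, Tao and Ziegler \cite{GTZ}, and adapt the factorisation of polynomial orbits from \cite{GTorbits,GTreg}. In \S\ref{sec scale} we use the dual--difference interchange of Peluse and Prendiville \cite{PP}, which belongs to the degree lowering method of \cite{Peluse,PP}. We alternate it between two functions, as in the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}.

In \S\ref{sec deduce} we reduce Theorems \ref{main} and \ref{criterion} to a recurrence lemma, which we prove in \S\ref{sec recurrence} using Theorem \ref{inverse}. After preparations in \S\S\ref{sec equi}--\ref{sec enlarge}, we analyse a single scale in \S\ref{sec degree} and pass to a larger scale in \S\ref{sec scale}. These steps are combined in \S\ref{sec inverse} to prove Theorem \ref{inverse}.

\subsection{Notation}
\subsubsection{Standard conventions}
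A function is \emph{$1$-bounded} if its modulus is at most $1$. We write $\cC$ for complex conjugation, $\Delta_vf(x):=f(x)\overline{f(x+v)}$ and $\Delta_{v_1,\dots,v_s}:=\Delta_{v_1}\cdots\Delta_{v_s}$. If $h=(h_1,\dots,h_s)$ has independent entries, $h^0,h^1$ are independent copies of $h$, and each $b_l$ is $1$-bounded and does not depend on $h_l$, then the box Cauchy--Schwarz inequality reads
\begin{equation}\label{box}
\bigl|\E\,F(h)b_1(h)\cdots b_s(h)\bigr|^{2^s}\leq\E\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}F(h_1^{\omega_1},\dots,h_s^{\omega_s}).
\end{equation}

A \emph{nilmanifold} $G/\Gamma$ is the quotient of a connected, simply connected nilpotent Lie group by a lattice. We write $\g$ for the Lie algebra, with its rational structure. A \emph{horizontal character} is a linear functional on $\g$ which vanishes on $[\g,\g]$ and is integral on $\log\Gamma$. Each proper rational subalgebra is annihilated by a non-zero horizontal character. A map $g:\R^d\to G$ is \emph{polynomial} if $\log g$ is, and a \emph{nilsequence} is a function $F(g(x)\Gamma)$ with $g$ polynomial and $F$ continuous. Fix an enumeration of the nilmanifolds, each with a Riemannian metric. The nilsequence has \emph{complexity at most $M$} if $G/\Gamma$ is among the first $M$ of these, $\deg\log g\leq M$, and $F$ is $1$-bounded and $M$-Lipschitz. Affine changes of variable in $x$ preserve complexity.

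From \S\ref{sec equi} onwards we work in an ultrapower. An element of $\ns\R$ is \emph{limited} if it is bounded by a standard number. We identify bounded internal measurable functions, and their integrals, with their standard parts. These functions represent all bounded Loeb measurable functions up to null sets, and Fubini's theorem applies to them. In a nilsequence the nilmanifold, the function $F$ and the degree are always standard, but the coefficients of $\log g$ are arbitrary elements of $\ns\g$.

\subsubsection{Local conventions}
Let $X:=\ns(\R^d/\Z^d)$ with Loeb measure, and define
\[
\Lambda_\gamma(f_0,\dots,f_k):=\E_t\int_X\prod_{i=0}^kf_i(x+\gamma_i(t))\dd x.
\]
A \emph{scale} is a number $L=2^{-a}$, with $a$ a non-negative nonstandard integer. It divides $X$ into dyadic cubes of side $L$, the \emph{$L$-cells}, each of which we identify with $\ns[0,1]^d$. Let $\cN$ be the closure of the nilsequences in $L^2(\ns[0,1]^d)$. The \emph{local nilfactor} $Z_L$ consists of those $f\in L^2(X)$ whose restriction to almost every $L$-cell lies in $\cN$. We write $\E(f|Z_L)$ for the orthogonal projection. The internal quantity
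\[
N_{M,L}(f):=\E_{L\text{-cells }Q}\ \sup_\psi\bigl|\E_{x\in Q}f(x)\psi(x)\bigr|,
\]
where $\psi$ has complexity at most $M$, is infinitesimal for all standard $M$ exactly when $f\perp Z_L$.

Let $\mu_L$ be the uniform probability measure on $[0,L]^d$. For scales $L_1,\dots,L_s$ set
\[
\|f\|_{L_1,\dots,L_s}^{2^s}:=\E_v\int_X\Delta_{v_1,\dots,v_s}f=\E_v\|\mu_{L_s}*\Delta_{v_1,\dots,v_{s-1}}f\|_2^2,
\]
where $v_l$ is the difference of two independent samples from $\mu_{L_l}$. This seminorm is symmetric in the scales. It does not decrease when a scale is appended, and does not increase when some $\mu_{L_l}$ is convolved with another probability measure. We write $\|f\|_{U^s(L)}$ when all the scales equal $L$. The basic properties of $Z_L$ are collected in Appendix \ref{app}.

\subsection{An outline of the proof}
\subsubsection{Continuity in the scale}
Let $\Lambda(L)$ be the value of $\Lambda_\gamma$ on the functions $\E(f_i|Z_L)$. For very small $L$ this is the original count, and Theorem \ref{inverse} asserts that it equals $\Lambda(1)$. We follow the monotone energy $\sum_i\|\E(f_i|Z_L)\|_2^2$ as $L$ increases. Any two points of the pattern turn out to be independent relative to $Z_L$. Consequently the change in $\Lambda(L)$ has no linear or quadratic term, and a loss of $\eps$ in energy changes $\Lambda(L)$ by only $o(\eps)$. Gradual losses of energy thus have no effect, and only jumps need attention.

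\subsubsection{Crossing a jump}
A jump occurs at a cut in the ordered set of scales. If the cut lies between $L$ and $L^{2/3}$, we use differencing to reduce to functions which are Lipschitz at scale $L$, and then linearise $\gamma$. Otherwise we show that a non-zero count forces correlation with nilsequences of one fixed complexity at all scales below the cut. This is an internal property, so it persists slightly beyond the cut. Separation is what keeps the degree of these nilsequences bounded.

\subsubsection{Recurrence}
It remains to count configurations weighted by a nilsequence. We zoom in at a point along a rapidly decreasing sequence of scales. In the absence of \eqref{obstruction}, any approximate relation between the points which recurs infinitely often can be made exact. The limiting distribution is then Haar measure on a subnilmanifold containing the diagonal, and this gives positivity.

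\section{Reduction to a recurrence lemma}\label{sec deduce}

\begin{lemma}[Recurrence]\label{recurrence}
Let $\gamma$ be separated and not obstructed, and let $\delta>0$. There exists an integer $N\geq2$ with the following property. Suppose that $A\subset[0,1]^d$ has measure at least $\delta$, and that $L_1,\dots,L_N>0$ satisfy $L_1\leq1/N$ and $L_{n+1}\leq L_n/N$. Then there exist $n,x,t$ such that $x+L_n\gamma_i(t)\in A$ for all $i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{criterion} given Lemma \ref{recurrence}]
Suppose that (ii) holds and that a dense set $A$ misses arbitrarily large dilates of $\gamma$. Choose $\delta>0$ such that $A$ has density at least $\delta$ in arbitrarily large cubes. Select $N$ missing dilates with successive ratios at least $N$, and one of these cubes which is at least $N$ times larger than all of them. Rescaling the cube to $[0,1]^d$ contradicts Lemma \ref{recurrence}.

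For the converse we follow the constructions of \cite{Bourgain,Graham,DKR}; separation is not needed. Given \eqref{obstruction}, let $A$ consist of those $x$ for which every $P_i(x)/2$ is at distance less than $1/(2k+2)$ from $\Z$. By Weyl's theorem $(P_i(x)/2)_i$ equidistributes in a subtorus, so $A$ is dense. If $\lambda$ is an odd integer then $\sum_iP_i(x+\lambda\gamma_i(t))/2=\lambda^r/2$ is at distance $1/2$ from $\Z$. Hence the points $x+\lambda\gamma_i(t)$ do not all lie in $A$.
\end{proof}

\begin{corollary}\label{gaps}
Let $y:[0,1]^m\to\R^d$ be real analytic, with image $S$ spanning $\R^d$. Every dense set contains progressions $x,x+y,\dots,x+ky$ with $y\in\lambda S$ for all large $\lambda$ if and only if no homogeneous polynomial of degree between $1$ and $k$ is identically $1$ on $S$. In that case the pattern $\gamma_i(t)=iy(t)$ is separated and not obstructed.
\end{corollary}

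\begin{proof}
If $R$ is such a polynomial, of degree $r$, then the identity $\sum_i(-1)^{r-i}\binom riR(x+iy)=r!R(y)$ shows that $\gamma$ is obstructed.

Suppose that there is no such polynomial. Then no non-zero linear form is constant on $S$. So for $\xi\neq0$ the function $e^{\xi\cdot y(t)}$ is non-constant, and its powers are linearly independent. Thus $\gamma$ is separated. Suppose that \eqref{obstruction} holds in degree $r$. Taking $x=0$ shows that $\sum_ii^rP_i$ is identically $1$ on $S$, so $r\geq k+1$. For $y\in S$, taking $x$ to be a multiple of $y$ and homogenising gives
\[
\sum_{i=0}^kP_i(y)(u+iv)^r=v^r\qquad(u,v\in\R).
\]
This is impossible, since the $r$th powers of $k+2\leq r+1$ pairwise non-proportional binary linear forms are linearly independent. Now apply Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} given Lemma \ref{recurrence}]
Let $S$ be a $(d-1)$-dimensional piece of the unit $\ell^p$-sphere inside the open positive orthant. Suppose that $R$ is homogeneous of degree $1\leq r\leq k$ and equals $1$ on $S$. By homogeneity, analyticity and continuity, $R(y)=\|y\|_p^r$ on the closed orthant. Hence for $u\geq0$ the function
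\[
(1+u^p)^{r/p}=1+(r/p)u^p+O(u^{2p})\qquad(u\to0)
\]
is a polynomial of degree at most $r$. This forces $p\in\{1,\dots,k\}$. So Corollary \ref{gaps} gives the first assertion. By Lemma \ref{recurrence}, the intervals $[N^{-2n},N^{1-2n}]$ with $1\leq n\leq N$ cannot each contain a missing gap length, which gives the second.
\end{proof}

We also record the promised description of separated algebraic patterns.

\begin{lemma}\label{algebraic}
A pattern whose coordinates are algebraic functions is separated if and only if no $\gamma_i-\gamma_j$ with $i\neq j$ takes its values in an affine hyperplane.
\end{lemma}

\begin{proof}
Necessity is clear. For sufficiency, fix $\xi\neq0$ and restrict to a generic line, so that $a_i:=\xi\cdot\gamma_i$ are algebraic functions of one variable with non-constant differences. Take a shortest relation $\sum c_ie^{a_i}=0$ with non-zero algebraic functions $c_i$. Divide by one term and differentiate. By minimality each resulting term vanishes, so $c=e^a$ is algebraic for some non-constant algebraic $a$. On a compact Riemann surface carrying $a$ and $c$, the form $\mathrm{d}c/c$ has only simple poles, whereas $\mathrm{d}a$ has a multiple pole. This is a contradiction.
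\end{proof}

\section{Equidistribution on nilmanifolds}\label{sec equi}

Our orbits have arbitrarily large coefficients, so we cannot replace $\gamma$ by a Taylor polynomial. We instead extend Leibman's criterion \cite{Leibman} to the functions that arise.

An $\ns\R$-algebra $\cA$ of internal smooth functions on a unit cube is \emph{tame} if it contains the constants, is closed under differentiation, and has the following property: for each non-zero $\phi\in\cA$, the function $\phi/\|\phi\|_\infty$ is infinitesimally close to a standard analytic function in $C^r$ for every standard $r$. In particular, limited elements of $\cA$ have limited derivatives. The $\ns\R$-span of the standard analytic functions is tame. We need one more example.

\begin{lemma}\label{tame}
Let $L>0$ be infinitesimal and let $t_1$ have standard part $t_0$. Consider the functions $\phi(u,t_1+L\tau)$, where $\phi(u,t)$ is standard, polynomial in $u$ and analytic near $t=t_0$. Their $\ns\R$-span is a tame algebra in the variables $(u,\tau)$.
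\end{lemma}

\begin{proof}
Consider $\sum_lc_l\phi_l(u,t_1+L\tau)$ with the $\phi_l$ linearly independent and $\max|c_l|=1$. For some standard $N$, the $N$-jets of the $\phi_l$ at $(0,t_0)$ are linearly independent. So some derivative of the sum, of order at most $N$, has modulus at least $cL^N$ at the origin, with $c>0$ standard. All derivatives of order greater than $N$ in $\tau$ are $O(L^{N+1})$. The sum therefore agrees with its Taylor polynomial of degree $N$ in $\tau$ up to an infinitesimal relative error in each $C^r$.
\end{proof}

An internal map $\Psi$ from a unit cube to $\ns G$ is \emph{equidistributed} if the standard part of $(u,\Psi(u)\Gamma)$ has the product of Lebesgue and Haar measure as its law.

\begin{lemma}[Equidistribution criterion]\label{leibman}
Suppose that the coordinates of $\log\Psi$ lie in a tame algebra, and that $\|\nabla\eta(\log\Psi)\|_\infty$ is unlimited for every non-zero horizontal character $\eta$. Then $\Psi$ is equidistributed.
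\end{lemma}

\begin{proof}
We induct on $\dim G$, and may assume that $G$ is non-trivial. Disintegrate the law $\mu$ in question into measures $\mu_u$ on $G/\Gamma$. The central torus of $G/\Gamma$ has countably many subtori. So by induction, for almost every $u$, the measure $\mu_u$ projects to Haar measure modulo every non-trivial central subtorus.

The logarithmic derivatives $(\partial_a\Psi)\Psi^{-1}$ have coordinates in the tame algebra, and one of them has unlimited supremum norm $R$. On dividing it by $R$ and taking standard parts we obtain an analytic map $Y(u)\in\g$ which is non-zero almost everywhere. If $F$ is smooth and vanishes for $u$ near the boundary, then
\[
0=R^{-1}\int\partial_a\bigl[F(u,\Psi(u)\Gamma)\bigr]\dd u.
\]
Taking standard parts gives $\int Y(u)F\dd\mu=0$. Hence almost every $\mu_u$ is invariant under $\exp(\R Y(u))$.

Convolve $\mu_u$ with a smooth probability density on the central torus. The result is still invariant, and has bounded density with respect to Haar measure. The Mautner phenomenon \cite{Moore} states that, in a unitary representation of a connected nilpotent Lie group, a vector fixed by a one-parameter subgroup is fixed by the normal subgroup it generates. Apply this to the density, then remove the convolution by taking a limit. A non-zero ideal of $\g$ meets the centre, so $\mu_u$ is invariant under a non-trivial central subtorus. It is therefore Haar measure.
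\end{proof}

Fix a positive integer $\kappa$, to be specified in \S\ref{sec enlarge}. A \emph{filtration of weight at most $W$} is a chain of rational subspaces
\[
\g=\g^\kappa\supset\g^{\kappa+1}\supset\cdots,\qquad[\g^a,\g^b]\subset\g^{a+b},\qquad\g^{W+1}=0.
\]
A map $\Psi$ of $u\in\R^d$, and possibly of further variables $\tau$, is \emph{adapted} if $\log\Psi=\sum_\alpha u^\alpha c_\alpha(\tau)$ with $c_\alpha(\tau)\in\ns\g^{\kappa+|\alpha|}$. Every polynomial map is adapted to some filtration, obtained by repeating the terms of the lower central series. Adapted maps form a group. Indeed, for adapted $\Psi_1,\Psi_2$ the Baker--Campbell--Hausdorff formula gives
\begin{equation}\label{BCH}
\partial_u^\alpha\bigl(\log(\Psi_1\Psi_2)-\log\Psi_1-\log\Psi_2\bigr)\in\ns\g^{2\kappa+|\alpha|}.
\end{equation}

\begin{lemma}[Factorisation]\label{factor}
Suppose that $\log\Psi$ has coordinates in one of the two tame algebras above, and that $\Psi(0)=1$. Then $\Psi=\eps\Psi'$, where $\log\eps$ has limited coordinates in the same algebra and $\Psi'$ is equidistributed in a connected rational subgroup $H$. If $\Psi$ is adapted, then $\eps$ and $\Psi'$ may be taken adapted.
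\end{lemma}

\begin{proof}
Begin with $\eps=1$ and $H=G$. If $\Psi'$ is not equidistributed in $H$, then $\eta(\log\Psi')$ is limited for some non-zero horizontal character $\eta$ of $H$. Choose $v\in\h$ with $\eta(v)=1$ and put $e:=\eta(\log\Psi')v$. Replace $\Psi'$ by $\exp(-e)\Psi'$, replace $\eps$ by $\eps\exp(e)$, and replace $\h$ by $\ker\eta$. This can happen at most $\dim G$ times. In the adapted case, with $\log\Psi'=\sum u^\alpha c_\alpha$, use instead $e:=\sum u^\alpha\eta(c_\alpha)v_\alpha$. Here $v_\alpha\in\h\cap\g^{\kappa+|\alpha|}$ satisfies $\eta(v_\alpha)=1$; if there is no such vector then $\eta(c_\alpha)=0$ and the term is omitted.
\end{proof}

A general $\Psi$ can be normalised by writing $\Psi(0)=a\gamma'$ with $a$ limited and $\gamma'\in\ns\Gamma$, and passing to $a^{-1}\Psi\gamma'^{-1}$.

A \emph{modulated nilsequence of weight at most $W$} is a function $F(u,g(u)\Gamma)$ of limited $u$, where $F$ is standard and continuous, and $g$ is adapted to a filtration of weight at most $W$. These functions form an algebra. Let $\cN^W$ be its closure in $L^2(\ns[0,1]^d)$, and define $Z_L^W$ from $\cN^W$ as $Z_L$ was defined from $\cN$. The variable $u$ can be recorded in an extra torus, so $\cN$ is the closure of $\bigcup_W\cN^W$. The following is a version of the irrationality of \cite{GTreg}.

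\begin{lemma}[Normal form]\label{normal}
A modulated nilsequence of weight at most $W$ has a representation of weight at most $W$, with $\log g=\sum_{\alpha\neq0}u^\alpha c_\alpha$ and no increase in $\sup|F|$, satisfying the following.
\begin{enumerate}[(i)]
\item Let $\fv\subset\g^w$ be a rational subspace containing $\g^{w+1}$ and all $[\g^a,\g^b]$ with $a+b=w$. If each $c_\alpha$ with $|\alpha|=w-\kappa$ is at limited distance from $\ns\fv$, then $\fv=\g^w$.
\item For each non-zero horizontal character $\eta$, some $\eta(c_\alpha)$ is unlimited.
\end{enumerate}
\end{lemma}

\begin{proof}
A limited polynomial factor on the left of $g$ can be absorbed into $F$. So we may assume that $g(0)=1$, and subject to this we minimise $\sum_w\dim\g^w$. In the situation of (i), choose limited $b_\alpha\in\ns\g^w$ with $c_\alpha-b_\alpha\in\ns\fv$, taking $b_0=0$ if $w=\kappa$. Multiply $g$ on the left by $\exp(-\sum_{|\alpha|=w-\kappa}u^\alpha b_\alpha)$. By \eqref{BCH}, the result is adapted to the filtration in which $\fv$ replaces $\g^w$. Minimality gives $\fv=\g^w$. For (ii), take the largest $w$ with $\eta(\g^w)\neq0$ and apply (i) to $\g^w\cap\ker\eta$.
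\end{proof}

\section{Enlarging the pattern}\label{sec enlarge}

Fix a separated pattern $\gamma$. We first arrange that one point of the pattern varies independently of each of the others.

\begin{lemma}\label{enlarge}
For each $i$ there exist an integer $C$ and a separated pattern $\beta=(0,\beta_1,\dots,\beta_J)$ such that $\beta_1,\dots,\beta_J$ are submersions almost everywhere and, for all $1$-bounded $f_0,\dots,f_k$,
\[
|\Lambda_\gamma(f_0,\dots,f_k)|^C\leq|\Lambda_\beta(f_i,f_1',\dots,f_J')|.
\]
Here each $f_j'$ is one of $f_0,\dots,f_k$ or its conjugate.
\end{lemma}

\begin{proof}
Start with the pattern $(\gamma_j-\gamma_i)_j$, relabelled so that $\beta_0=0$. Suppose that some $\beta_l$ with $l\neq0$ has generic rank less than $d$. Shift $x$ by $-\beta_l(t)$ and apply Cauchy--Schwarz to remove the $l$th function. This bounds $|\Lambda_\beta|^2$ by a count for the pattern consisting of
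\[
\beta_j(t)\quad\text{and}\quad\beta_l(t)+\beta_j(t')-\beta_l(t')\qquad(j\neq l).
\]
The new pattern is separated. Indeed, after division by $e^{\xi\cdot\beta_l(t)}$, a linear relation equates a function of $t$ with a function of $t'$. Both are then constant, and separation of $\beta$ forces all coefficients to vanish.

Separation also implies that the first partial derivatives of $\beta_j-\beta_l$, taken over all points, span $\R^d$. Each new map therefore has larger generic rank than $\beta_l$. We have replaced one map by finitely many of larger rank, so the process terminates.
\end{proof}

The next lemma shows that if $\sum_j\phi_j(x+\beta_j(t))=0$ then $\phi_0$ is a polynomial of bounded degree. It is important that the order of $\cD_\sigma$ does not exceed $|\sigma|$, since this allows us to rescale without loss.

\begin{lemma}[A differential identity]\label{identity}
Let $\beta$ be as in Lemma \ref{enlarge}. For every multi-index $\sigma$ with $|\sigma|$ sufficiently large, there is a differential operator $\cD_\sigma$ in $(x,t)$ of order at most $|\sigma|$, whose coefficients are meromorphic functions of $t$ alone, such that for all smooth $\phi$
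\[
\cD_\sigma[\phi(x)]=\partial^\sigma\phi(x),\qquad\cD_\sigma[\phi(x+\beta_j(t))]=0\quad(1\leq j\leq J).
\]
\end{lemma}

\begin{proof}
Let $K$ be the field of meromorphic functions of $t$. An operator with coefficients in $K$ sends $\phi(x+\beta_j(t))$ to $(q_j(t,\partial)\phi)(x+\beta_j(t))$ for some $q_j\in K[\xi]$. Call $(q_0,\dots,q_J)$ its \emph{symbol}. The symbols form a $K[\xi]$-submodule $\cM$ of the free module with basis $e_0,\dots,e_J$. Composition with $\partial_{t_a}-\partial_{t_a}\beta_j\cdot\nabla_x$ shows that
\begin{equation}\label{closed}
qe_j\in\cM\quad\Longrightarrow\quad(\partial_{t_a}q)e_j\in\cM.
\end{equation}

We claim that the ideal $\{q\in\R[\xi]:qe_j\in\cM\}$ has no complex zero $\xi_0\neq0$. Linearly independent analytic functions have a non-zero generalised Wronskian. So by separation there are multi-indices $\alpha_0,\dots,\alpha_J$ for which
\[
D(t,\xi):=\det\bigl(e^{-\xi\cdot\beta_l}\partial_t^{\alpha_n}e^{\xi\cdot\beta_l}\bigr)_{n,l}
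\]
does not vanish identically at $\xi=\xi_0$. The rows are the symbols of the $\partial_t^{\alpha_n}$, so $De_j\in\cM$ by Cramer's rule. Write $D=\sum_lw_l(t)q_l(\xi)$ with the $w_l$ linearly independent over $\R$. By \eqref{closed}, and Cramer's rule for a generalised Wronskian of the $w_l$, each $q_le_j$ lies in $\cM$. Some $q_l(\xi_0)$ is non-zero, proving the claim.

By the Nullstellensatz there are $N,C\geq1$ such that every $\xi_a^Ne_j$ is the symbol of an operator $\cD_{a,j}$ of order at most $N+C$. It remains to remove the excess $C$. Fix $a$. For $j\geq1$ choose a meromorphic vector field $V_j$ in $t$ such that $V_j\beta_j$ is the $a$th coordinate vector. Composing on the left with $\partial_{x_a}-V_j$ raises the $\xi$-degree of each entry of a symbol by at most one, and does not raise that of the $j$th entry. Hence
\[
\mathcal{E}:=\prod_{j=1}^J(\partial_{x_a}-V_j)^C
\]
has symbol $(\xi_a^{CJ},q_1,\dots,q_J)$ with $\deg q_j\leq C(J-1)$. The operator
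\[
\partial_{x_a}^N\mathcal{E}-\sum_{j=1}^Jq_j(t,\partial_x)\cD_{a,j}
\]
has order at most $N+CJ$ and symbol $\xi_a^{N+CJ}e_0$. Composing with derivatives in $x$ deals with every $|\sigma|\geq d(N+CJ)$.
\end{proof}

We now fix $\kappa$ so large that Lemma \ref{identity} holds whenever $|\sigma|=\kappa-1$, for each of the $k+1$ patterns $\beta$ supplied by Lemma \ref{enlarge}. Let $W_0$ be the largest of the corresponding numbers $2\kappa J$. A standard interior point $t_0$ is \emph{good} for $\beta$ if $\beta_1,\dots,\beta_J$ are submersions there and the coefficients of these $\cD_\sigma$ are analytic there. Almost every point is good.

\section{Degree lowering at a single scale}\label{sec degree}

Our aim in this section is Lemma \ref{single}, which extracts a nilsequence of bounded complexity from nilsequences of arbitrary complexity.

Fix one of the patterns $\beta$, an infinitesimal scale $L$, and a point $t_1$ with good standard part $t_0$. Put $b_j(\tau):=(\beta_j(t_1+L\tau)-\beta_j(t_1))/L$. Its standard part is $B_j\tau$, where $B_j$ is the derivative of $\beta_j$ at $t_0$. Restricting $x$ and $t$ to cubes of side $L$ in $\Lambda_\beta$ produces the form
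\[
\Lambda^{\mathrm{loc}}(\phi_0,\dots,\phi_J):=\iint\prod_{j=0}^J\phi_j(u+b_j(\tau))\dd u\dd\tau,
\]
where $u$ and $\tau$ range over unit cubes. In these variables $L^{|\sigma|}\cD_\sigma$ has limited coefficients independent of $u$. We denote it again by $\cD_\sigma$. It sends $\phi(u)$ to $\partial^\sigma\phi(u)$, and annihilates $\phi(u+b_j(\tau))$ for $j\geq1$.

Let $\phi_j(u)=F_j(u,g_j(u)\Gamma_j)$ be modulated nilsequences of weight at most $W$, in normal form and with $|F_j|\leq1$. Give $\g:=\g_0\oplus\dots\oplus\g_J$ the product filtration. The map $\Psi(u,\tau):=(g_j(u+b_j(\tau)))_j$ is adapted, and $\Psi(0)=1$. Lemmas \ref{tame} and \ref{factor} give an adapted factorisation $\Psi=\eps\Psi'$ and a subgroup $H$, with Lie algebra $\h$ and lattice $\Gamma_H$, such that
\begin{equation}\label{formula}
\Lambda^{\mathrm{loc}}=\iint\int_{H/\Gamma_H}\prod_{j=0}^JF_j\bigl(u+B_j\tau,\eps_j(u,\tau)z_j\bigr)\dd z\dd u\dd\tau.
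\end{equation}

\begin{lemma}\label{pairs}
For each $j\geq1$ the projection $\h\to\g_0\oplus\g_j$ is surjective.
\end{lemma}

\begin{proof}
Otherwise there are horizontal characters $\eta_0,\eta_j$, not both zero, such that
\[
\eta_0(\log g_0(u))+\eta_j\bigl(\log g_j(u+b_j(\tau))\bigr)
\]
is limited. As $B_j$ is surjective, the image of $b_j$ contains a standard ball. Taking $u=0$ shows that the polynomial $\eta_j(\log g_j)$ is limited on this ball, and so has limited coefficients. Lemma \ref{normal}(ii) gives $\eta_j=0$, and then $\eta_0=0$.
\end{proof}

\begin{lemma}[Lowering the weight]\label{lower}
If $W\geq W_0$ then $|\Lambda^{\mathrm{loc}}|\leq\|\E(\phi_0|\cN^{W-1})\|_2$.
\end{lemma}

\begin{proof}
Regard $\g_0$ as a summand of $\g$. It suffices to prove that
\begin{equation}\label{top}
\g_0^W\subset\h.
\end{equation}
Indeed, by \eqref{formula} we may then average $F_0$ over the central torus belonging to $\g_0^W$ without changing $\Lambda^{\mathrm{loc}}$. The resulting function $\phi_0'$ has weight at most $W-1$. Since $g_0$ is equidistributed we have $\langle\phi_0,\phi_0'\rangle=\|\phi_0'\|_2^2$. Therefore $|\Lambda^{\mathrm{loc}}|\leq\|\phi_0'\|_2\leq\|\E(\phi_0|\cN^{W-1})\|_2$.

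Put $E^w:=\g^w$ if $w<2\kappa$, and $E^w:=\g_0^w$ if $w\geq2\kappa$. Let $\fv^w$ be the projection to $\g_0$ of $E^w\cap(\h+\g^{w+1})$. This is a rational subspace lying between $\g_0^{w+1}$ and $\g_0^w$. We claim that each coefficient $c_\alpha$ of $\log g_0$ with $|\alpha|=w-\kappa$ is at limited distance from $\ns\fv^w$.

If $w<2\kappa$, let $\cD:=\partial_u^\alpha$. Otherwise write $\alpha=\sigma+\rho$ with $|\sigma|=\kappa-1$, and let $\cD:=\cD_\sigma\partial_u^\rho$. In both cases $Y:=(\cD\log\Psi)(0)$ lies in $\ns E^w$ and has zeroth component $\alpha!c_\alpha$. Moreover \eqref{BCH} gives
\[
Y\equiv(\cD\log\eps)(0)+(\cD\log\Psi')(0)\pmod{\ns\g^{w+1}},
\]
where in the second case we use $2\kappa+|\rho|=w+1$. The first term is limited and the second lies in $\ns\h$. A vector at limited distance from two standard subspaces is at limited distance from their intersection, so the claim follows.

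Lemma \ref{normal}(i) now gives $\g_0^w=\fv^w+\sum_{a+b=w}[\g_0^a,\g_0^b]$. By induction on $w$, the space $\g_0^W$ is spanned by iterated brackets of vectors $v_l\in\fv^{w_l}$ with $w_1+\dots+w_r=W$.

Suppose that $r\leq J$. Then some $w_l$ is at least $2\kappa$. Lift each $v_l$ to $E^{w_l}\cap(\h+\g^{w_l+1})$. Since $\g^{W+1}=0$, the bracket of the lifts lies in $\h$. One of the lifts lies in the ideal $\g_0$, so this bracket equals the original one.

If $r>J$, the bracket lies in the $J$th term of the lower central series of $\g_0$. This term is spanned by vectors $[y_1,[y_2,\dots,y_J]]$. By Lemma \ref{pairs} we can lift $y_j$ to an element of $\h$ whose $j$th component vanishes, and again the bracket of the lifts equals the original one. This proves \eqref{top}.
\end{proof}

Having bounded the weight, we bound the remaining aspects of the complexity.

\begin{lemma}\label{uniform}
For each $\delta>0$ there is a standard $M$, depending only on $\delta$ and $\gamma$, with the following property. If $W=W_0$ and $|\Lambda^{\mathrm{loc}}|\geq\delta$, then $|\int\phi_0\Phi|\geq1/M$ for some $1$-bounded $\Phi\in\cN^{W_0}$. Furthermore, on each cube of some standard dyadic grid, $\Phi$ is an average of nilsequences of complexity at most $M$.
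\end{lemma}

\begin{proof}
For a set of $u$ of measure at least $\delta/2$, there exists $\tau$ such that the inner integral in \eqref{formula} has modulus at least $\delta/2$. Fix such a pair and put $F:=F_0(u,\cdot)$. Since $H$ maps onto $G_0$, a translation of $z$ shows that
\[
\biggl|\int_{H/\Gamma_H}F(z_0)\prod_{j=1}^J\tilde F_j(z_j)\dd z\biggr|\geq\delta/2
\]
for some $1$-bounded $\tilde F_j$. Given $Y\in\g_0$, use Lemma \ref{pairs} to choose $Y_j\in\h$ with zeroth component $Y$ and $j$th component $0$. Replace $z$ by $\exp(h_1Y_1)\cdots\exp(h_JY_J)z$ and average over $h\in[0,1]^J$. The $j$th factor does not depend on $h_j$, so \eqref{box} gives
\[
\int_{G_0/\Gamma_0}\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^J}\cC^{|\omega|}F\bigl(\exp((h_1^{\omega_1}+\dots+h_J^{\omega_J})Y)y\bigr)\dd y\geq(\delta/2)^{2^J}.
\]
By transfer this holds for all $Y\in\ns\g_0$. Choose $Y$ so that $\eta(Y)$ is unlimited for every non-zero horizontal character $\eta$. By Lemma \ref{GTZ} there exist $y$ and a nilsequence $F'(g'(v)\Gamma')$ with
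\[
\bigl|\E_{v\in[0,J]}F(\exp(vY)y)F'(g'(v)\Gamma')\bigr|\geq c.
\]
Here $c>0$ and the bound on the complexity depend only on $\delta$ and $J$.

Normalise the joint orbit in $G_0\times G'$ and apply Lemma \ref{factor}. We obtain a connected rational subgroup $K$, with lattice $\Gamma_K$, which maps onto $G_0$ by the choice of $Y$. Freezing the limited factor at a suitable $v$, and translating by an element of $K$, we find $a\in G'$ such that
\[
\biggl|\int_{K/\Gamma_K}F(z_0)F'(az')\dd z\biggr|\geq c.
\]
Let $K'\leq G'$ be the kernel of $K\to G_0$, with lattice $\Gamma_{K'}$. Let $\Gamma_0'$ be the image of $\Gamma_K$ in $G_0$, which has finite index in $\Gamma_0$. Choose a linear map $\ell:\g_0\to\g'$ whose graph lies in the Lie algebra of $K$. Then
\[
F^\sharp(g\Gamma_0'):=\int_{K'/\Gamma_{K'}}F'\bigl(a\exp(\ell(\log g))z\bigr)\dd z
\]
is the average of $F'(az')$ over a fibre of $K/\Gamma_K\to G_0/\Gamma_0'$. It is continuous and $1$-bounded, and $|\int FF^\sharp|\geq c$. The function $F^\sharp(g_0(\cdot)\Gamma_0')$ has weight at most $W_0$. Since $\deg\log g_0\leq W_0$, the displayed formula also exhibits it as an average of nilsequences on $G'/\Gamma'$ of bounded complexity.

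Finally, choose a standard dyadic grid so fine that $F_0(u,y)$ varies by at most $c/2$ as $u$ ranges over any one cube. On each cube containing one of our points $u$, let $\Phi$ be a suitable unimodular multiple of the corresponding $F^\sharp(g_0(\cdot)\Gamma_0')$. Set $\Phi=0$ on the other cubes. By Lemmas \ref{leibman} and \ref{normal}, the map $g_0$ is equidistributed modulo $\Gamma_0'$, whence $|\int\phi_0\Phi|\geq c\delta/4$.
\end{proof}

\begin{lemma}[Bounded complexity]\label{single}
For each $\delta>0$ there is a standard $M=M(\delta,\gamma)$ with the following property. Let $L''<L$ be scales with $L$ and $L''/L$ infinitesimal. If $f_0,\dots,f_k\in Z_L$ are $1$-bounded and $|\Lambda_\gamma(f_0,\dots,f_k)|\geq\delta$, then $N_{M,L''}(f_i)\geq1/M$ for every $i$.
\end{lemma}

\begin{proof}
Each $\Lambda_\beta$ is an average of forms $\Lambda^{\mathrm{loc}}$, indexed by an $L$-cell $Q$ and a point $t_1$, and almost every $t_1$ has good standard part. By Lemma \ref{basic}, for almost every such index the functions arising from $Z_L^W$ can be approximated by modulated nilsequences of weight at most $W$. So for $W\geq W_0$, Lemmas \ref{enlarge} and \ref{lower} show that $\Lambda_\gamma$ vanishes on bounded functions in $Z_L^W$ as soon as one of them is orthogonal to $Z_L^{W-1}$.

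It follows that the count for the functions $\E(f_j|Z_L^W)$ is independent of $W\geq W_0$. Letting $W\to\infty$, we see that $\tilde f_j:=\E(f_j|Z_L^{W_0})$ have the same count as the $f_j$. Fix $i$ and apply Lemma \ref{enlarge} to the $\tilde f_j$. For some $t_1$ with good standard part, a proportion at least $\delta^C/2$ of cells $Q$ satisfy $|\Lambda^{\mathrm{loc}}|\geq\delta^C/2$. On almost every such cell, approximation and Lemma \ref{uniform} supply $\Phi\in\cN^{W_0}$ with
\[
|\E_Qf_i\Phi|=|\E_Q\tilde f_i\Phi|\geq1/(2M_1),
\]
where $M_1=M_1(\delta,\gamma)$. On each $L''$-cell inside $Q$, the function $\Phi$ is an average of nilsequences of complexity at most $M_1$. Hence $N_{M_1,L''}(f_i)\geq\delta^C/(5M_1)$.
\end{proof}

\section{Increasing the scale}\label{sec scale}

In this section $L$ is an infinitesimal scale and $L'$ is the least scale with $L'\geq L^{2/3}$.

\begin{lemma}\label{step}
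If $f_0,\dots,f_k\in Z_L$ are bounded and some $f_i$ is orthogonal to $Z_{L'}$, then $\Lambda_\gamma(f_0,\dots,f_k)=0$.
\end{lemma}

Call an internal function \emph{regular} if its Lipschitz constant is $O(1/L)$. Regular bounded functions lie in every $Z_L^W$. Write $\|\cdot\|_{a,b}$ for the seminorm with $a$ scales equal to $L$ and $b$ scales equal to $L'$. For regular functions we can linearise on short intervals, as is done for instance in \cite{CDR}.

\begin{lemma}[Linearisation]\label{linear}
Lemma \ref{step} holds when all the functions are regular.
\end{lemma}

\begin{proof}
Normalise the functions to be $1$-bounded and suppose that $\Lambda_\gamma\neq0$. Then $\Lambda_\beta(f_i,f_1',\dots,f_J')\neq0$ by Lemma \ref{enlarge}. On a cube of side $L^{3/5}$, each $\beta_j$ is affine up to an error $O(L^{6/5})$, which regular functions do not detect. So for some $t$ with good standard part we have
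\[
\E_{\tau\in[0,L^{3/5}]^{m'}}\int_Xf_i(x)\prod_{j=1}^Jf_j'(x+\beta_j(t)+B_j\tau)\dd x\neq0.
\]
Here $m'$ is the number of parameters of $\beta$, and $B_j$ is the derivative of $\beta_j$ at $t$. Let $R_j$ be a limited right inverse of $B_j$. For $h_1,\dots,h_J\in[0,L']^d$, replace $x$ by $x+\sum h_j$ and $\tau$ by $\tau-\sum R_jh_j$. The error is infinitesimal, since $L'/L^{3/5}$ is. The $j$th factor does not depend on $h_j$. Averaging over $h$ and applying \eqref{box} gives $\|f_i\|_{0,J}>0$. By Lemma \ref{norms}, $f_i$ is not orthogonal to $Z_{L'}$.
\end{proof}

The next lemma is the form of the interchange from \cite{PP} that we require; see also \cite{FK}.

\begin{lemma}[Dual--difference interchange]\label{interchange}
Let $D=\E_tF_t$, where $F_t$ is an internal family of $1$-bounded functions. Suppose that $\|D\|_{a,b}>0$ with $a,b\geq1$. Then there are $1$-bounded regular functions $u_{v,v'}$ such that
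\[
\E_{v,v'}\biggl|\E_t\int_Xu_{v,v'}\,\Delta_{v'-v}F_t\biggr|>0,
\]
where $v,v'$ are independent tuples distributed as in the definition of $\|\cdot\|_{a-1,b}$.
\end{lemma}

\begin{proof}
We have $\|D\|_{a,b}^{2^{a+b}}=\E_v\int u_v\Delta_vD$, where $u_v$ is the convolution of $\overline{\Delta_vD}$ with $\mu_L$ and its reflection. This function is $1$-bounded and regular. Every factor of $\Delta_vD(x)$ omits some entry of $v$, apart from the one evaluated at $x+\sum_lv_l$. Expand that factor as an average over $t$, and apply \eqref{box} in $v$ for fixed $x$ and $t$. After shifting $x$ by $-\sum_lv_l$, and conjugating if necessary, we obtain the stated expression. Each $u_{v,v'}$ is a product of translates of the functions $u$ and their conjugates.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
By Lemma \ref{norms}, projection onto $Z_L^W$ preserves orthogonality to $Z_{L'}$. Letting $W\to\infty$, we may therefore fix $W$ and work with $1$-bounded internal functions in $Z_L^W$.

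For $S\subset\{0,\dots,k\}$, call a tuple of such functions an \emph{$S$-tuple} if its count $\Lambda_\gamma$ is non-zero and $f_j$ is regular for all $j\notin S$. We prove by induction on $|S|$ that no member of an $S$-tuple is orthogonal to $Z_{L'}$. The case $S=\emptyset$ is Lemma \ref{linear}. In general we have $\Lambda_\gamma=\int f_iD_i$, where the dual function
\[
D_i(x):=\E_t\prod_{j\neq i}f_j(x+\gamma_j(t)-\gamma_i(t))
\]
lies in $Z_L^W$.

If $S=\{i\}$ then $D_i$ is regular. So for large standard $K$, the count remains non-zero when $f_i$ is replaced by the regular function $\mu_{L/K}*f_i$. Convolution preserves orthogonality to $Z_{L'}$, and we conclude by Lemma \ref{linear}.

Now let $|S|\geq2$. Write $P(i,a)$ for the assertion that every $S$-tuple satisfies $\|f_i\|_{a,b}>0$ for some $b\geq1$. Lemma \ref{norms} gives $P(i,W+1)$ for all $i$. We claim that
\begin{equation}\label{pingpong}
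P(i,a)\Longrightarrow P(j,a-1)\qquad(i\in S,\ j\neq i,\ a\geq1).
\end{equation}
Given an $S$-tuple, replace $f_i$ by $\overline{D_i}$. The count becomes $\|D_i\|_2^2>0$, so this is another $S$-tuple, and $\|D_i\|_{a,b}>0$ for some $b$. By Lemma \ref{interchange}, for a set of $(v,v')$ of positive measure, the functions $\Delta_{v'-v}f_j$ ($j\neq i$) and $u_{v,v'}$ form an $(S\setminus\{i\})$-tuple. By the induction hypothesis and countable additivity, there exists $b'$ such that
\[
0<\E_{v,v'}\|\Delta_{v'-v}f_j\|_{0,b'}^{2^{b'}}\leq\|f_j\|_{a-1,b+b'}^{2^{a-1+b+b'}}.
\]
This proves \eqref{pingpong}. Alternating between two elements of $S$, we obtain $P(i,1)$ for both of them, and then $P(j,0)$ for every $j$. Lemma \ref{norms} completes the induction.
\end{proof}

\section{The inverse theorem for analytic patterns}\label{sec inverse}

Fix $i\neq j$ and put $\theta:=\gamma_i-\gamma_j$. The first partial derivatives of $\theta$, over all points, span $\R^d$. So the analytic map
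\begin{equation}\label{walk}
v(t_1,\dots,t_{2d}):=\theta(t_1)-\theta(t_2)+\dots-\theta(t_{2d})
\end{equation}
is a submersion almost everywhere, and its law is absolutely continuous. In particular the law $\nu$ of $\theta$ satisfies $\hat\nu(\xi)\to0$ as $|\xi|\to\infty$.

\begin{lemma}[Relative pairwise independence]\label{pairwise}
Let $L$ be any scale and let $f_0,\dots,f_k$ be bounded. If $f_i\perp Z_L$ and $f_l\in Z_L$ for all $l\notin\{i,j\}$, then $\Lambda_\gamma(f_0,\dots,f_k)=0$.
\end{lemma}

\begin{proof}
We have $\Lambda_\gamma=\int f_j\,Tf_i$, where $T$ is the bounded operator
\[
Tf(x):=\E_tf(x+\theta(t))\prod_{l\neq i,j}f_l(x+\gamma_l(t)-\gamma_j(t)).
\]
The quantity $\langle f_i,(T^*T)^df_i\rangle$ is an average over $t_1,\dots,t_{2d}$ of integrals $\int w\,\Delta_vf_i$. Here $v$ is given by \eqref{walk}, after relabelling. The weight $w$ is a product of translates of the $f_l$ with $l\neq i,j$ and their conjugates, so $w\in Z_L$. For every $s$, Lemma \ref{norms} gives
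\[
\int_X\|\Delta_vf_i\|_{U^s(L)}^{2^s}\dd v\leq\|f_i\|_{U^{s+1}(L)}^{2^{s+1}}=0.
\]
Thus $\Delta_vf_i\perp Z_L$ for almost every $v\in X$. Since \eqref{walk} has a standard absolutely continuous law, almost all of our integrals vanish. Hence $\langle f_i,(T^*T)^df_i\rangle=0$, and the spectral theorem gives $Tf_i=0$.
\end{proof}

Fix $1$-bounded functions $f_0,\dots,f_k$ on $X$, and define
\[
\Lambda(L):=\Lambda_\gamma\bigl(\E(f_0|Z_L),\dots,\E(f_k|Z_L)\bigr),\qquad e(L):=\sum_{l=0}^k\|\E(f_l|Z_L)\|_2^2.
\]
The energy $e$ is non-increasing and takes values in $[0,k+1]$.

\begin{lemma}[Small steps]\label{small}
If $L\leq L'$ and $e(L)-e(L')\leq\eps$, then $\Lambda(L)-\Lambda(L')=o(\eps)$ as $\eps\to0$, uniformly in $L$ and $L'$.
\end{lemma}

\begin{proof}
Put $g_l:=\E(f_l|Z_L)-\E(f_l|Z_{L'})$. Then $|g_l|\leq2$, $\|g_l\|_2^2\leq\eps$ and $g_l\perp Z_{L'}$. Expand $\Lambda(L)-\Lambda(L')$ in the $g_l$. By Lemma \ref{pairwise}, the terms containing only one or two of them vanish. Consider a term containing $g_i,g_j,g_l$, and fix $\eta>0$. The region where the value of $g_i$ or $g_j$ has modulus at most $\eta$ contributes $O(\eta\eps)$, by Cauchy--Schwarz in the other two functions. The sets $S_i:=\{|g_i|>\eta\}$ and $S_j:=\{|g_j|>\eta\}$ have measure at most $\eps/\eta^2$. By Plancherel's theorem, for any $R\geq1$ the remaining region has measure
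\[
\E_t\int_X1_{S_i}(x+\theta(t))1_{S_j}(x)\dd x\leq(2R+1)^d\frac{\eps^2}{\eta^4}+\frac{\eps}{\eta^2}\sup_{|\xi|>R}|\hat\nu(\xi)|.
\]
Divide by $\eps$ and let $\eps\to0$, then $R\to\infty$, then $\eta\to0$.
\end{proof}

Let $\cL$ be a non-empty initial segment of the scales, not necessarily internal, with $1\notin\cL$. Monotone nets of projections converge strongly. So $\Lambda(L)$ has a limit as $L$ increases within $\cL$, and a limit as $L$ decreases within the complement of $\cL$.

\begin{lemma}[No jumps]\label{jumps}
These two limits are equal.
\end{lemma}

\begin{proof}
By telescoping it suffices to show that $\Lambda_\gamma(g_0,\dots,g_k)=0$ whenever the $g_l$ are $1$-bounded and lie in $Z_L$ for all $L\in\cL$, and some $g_i$ is orthogonal to $Z_L$ for all $L\notin\cL$.

If $\cL$ contains a scale which is not infinitesimal, then $g_i\in Z_1$ and so $g_i=0$. Suppose then that $\cL$ consists of infinitesimals, and define $L'$ from $L$ as in \S\ref{sec scale}. If $L'\notin\cL$ for some $L\in\cL$, we are done by Lemma \ref{step}.

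In the remaining case $L'\in\cL$ for all $L\in\cL$, so $\cL$ has no largest element. Suppose that the count has modulus $\delta>0$. Apply Lemma \ref{single} to each pair $L<L'$ with $L\in\cL$. We find a single standard $M$ such that the internal set $\{L:N_{M,L}(g_i)\geq1/M\}$ contains $\cL$. This set has a largest element $L_*$, which cannot lie in $\cL$. But $g_i$ is not orthogonal to $Z_{L_*}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverse}]
Partition the scales into at most $1+(k+1)/\eps$ intervals according to the value of $\lfloor e(L)/\eps\rfloor$. By Lemma \ref{small}, $\Lambda(L)$ varies by $o(\eps)$ on each interval. By Lemma \ref{jumps}, it does not jump between consecutive intervals. Letting $\eps\to0$ shows that $\Lambda(L)$ is constant. All the $f_l$ lie in $Z_L$ once $L$ is small enough, so
\begin{equation}\label{characteristic}
\Lambda_\gamma(f_0,\dots,f_k)=\Lambda_\gamma\bigl(\E(f_0|Z_1),\dots,\E(f_k|Z_1)\bigr).
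\end{equation}

In the setting of the theorem, translate and rescale so that $B\subset[0,1/4]^d$ and $|\gamma_i|\leq1/8$. The count on $\R^d$ then agrees with the count on the torus. If the theorem failed for every $M$, an ultralimit of counterexamples would have non-zero count and some $f_i\perp Z_1$. This contradicts \eqref{characteristic}.
\end{proof}

\section{The recurrence lemma}\label{sec recurrence}

We now prove Lemma \ref{recurrence}. Subtracting $\gamma_0$ from each $\gamma_i$, we may assume that $\gamma_0=0$. Suppose that the lemma fails for every $N$. An ultralimit gives an internal set $A\subset X$ of measure at least $\delta$, and positive numbers $L_1,L_2,\dots$ with $L_1$ and every $L_{n+1}/L_n$ infinitesimal, such that $\Lambda_{L_n\gamma}(1_A,\dots,1_A)=0$ for all standard $n$. All limits in $n$ are taken through standard integers. The next lemma is the only place where we use that $\gamma$ is not obstructed.

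\begin{lemma}\label{tangent}
Let $g$ be a polynomial map into $\ns G$ with $g(0)=1$. Let $\nu_n$ be the law of the standard part of
\[
\bigl(g(L_n(u+\gamma_i(t)))\Gamma\bigr)_{0\leq i\leq k},
\]
where $u$ and $t$ are uniform in unit cubes. There are connected rational subgroups $G'\leq G$ and $H\leq(G')^{k+1}$, with $H$ containing the diagonal copy of $G'$, such that $\nu_n$ converges weakly to Haar measure on $H\Gamma^{k+1}/\Gamma^{k+1}$.
\end{lemma}

\begin{proof}
For a rational subalgebra $\h\subset\g^{k+1}$, let $\fp(\h)$ consist of the polynomials $q:\R^d\to\g$ such that
\[
\bigl(q(x+\lambda\gamma_i(t))\bigr)_i\in\h\qquad\text{for all }x,\ \lambda\text{ and }t.
\]
This is a Lie algebra under the pointwise bracket. It is invariant under dilation, so it is the direct sum of its homogeneous parts $\fp_r(\h)$. Choose $\h$ of least dimension for which there exists $p\in\ns\fp(\h)$, of standard degree and with $p(0)=0$, having the following property: for some $n$, the points $g(x)\Gamma$ and $\exp(p(x))\Gamma$ are infinitesimally close whenever $x=O(L_n)$. The choice $\h=\g^{k+1}$ is admissible, so a least one exists.

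Let $\g':=\{v:(v,\dots,v)\in\h\}$. Taking $\lambda=0$ shows that $p$ has values in $\ns\g'$. By minimality $\h\subset(\g')^{k+1}$. Put $G':=\exp\g'$ and $H:=\exp\h$, and define
\[
\Psi_n(u,t):=\bigl(\exp p(L_n(u+\gamma_i(t)))\bigr)_i\in\ns H.
\]

We claim that for each non-zero horizontal character $\eta$ of $H$, the gradient of $\eta(\log\Psi_n)$ is limited for only finitely many $n$. Suppose otherwise. Define $Tq(u,t):=\eta\bigl((q(u+\gamma_i(t)))_i\bigr)$ and decompose $p=p_1+\dots+p_D$ into homogeneous parts, so that
\[
\eta(\log\Psi_n)=\sum_{r=1}^DL_n^r\,Tp_r.
\]
Take $D+1$ indices at which the gradient is limited, and let $n$ be the largest. The polynomial $z\mapsto\sum_rz^rL_n^r\nabla Tp_r$ is limited at points $1=z_0<\dots<z_D$ with unlimited successive ratios. The Lagrange polynomials for these points have limited coefficients. Hence each $L_n^r\nabla Tp_r$ is limited.

The standard finite-dimensional space $T\fp_r(\h)$ contains no non-zero constant, since extending $\eta$ linearly to $\g^{k+1}$ would otherwise give \eqref{obstruction}. So $L_n^rTp_r$ is itself limited, and equals $Tq_r$ for some limited $q_r\in\ns\fp_r(\h)$. With $q:=\sum q_r$, set
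\[
p'(x):=\log\bigl(\exp(-q(x/L_n))\exp p(x)\bigr).
\]
This differs from $\sum_r(p_r-L_n^{-r}q_r)$ by brackets of elements of $\ns\fp(\h)$. Since $\eta$ annihilates brackets, homogeneity gives $p'\in\ns\fp(\ker\eta)$. Also $q(x/L_n)$ is infinitesimal when $x=O(L_{n+1})$. This contradicts the minimality of $\h$ and proves the claim.

The coordinates of all the $\log\Psi_n$ lie in the $\ns\R$-span of one finite set of standard analytic functions. Fix a continuous test function and a tolerance. By Lemma \ref{leibman} and an ultralimit argument, there are a finite set of non-zero horizontal characters and a standard $K$ such that any map in this span is equidistributed to within the tolerance, provided that $\|\nabla\eta(\log\Psi)\|_\infty\geq K$ for those characters. By the claim, this applies to $\Psi_n$ for all large $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{recurrence}]
Let $Z^{(n)}$ be the local nilfactor at a scale comparable to $L_n$. Apply Theorem \ref{inverse}, by transfer, on cubes of side comparable to $L_n$. It shows that $\Lambda_{L_n\gamma}$ vanishes whenever one of its arguments is orthogonal to $Z^{(n)}$. Let $f$ be the projection of $1_A$ onto the closure of $\bigcup_nZ^{(n)}$. Then $0\leq f\leq1$, $\int f\geq\delta$ and
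\[
\Lambda_{L_n\gamma}(f,\dots,f)=0\qquad\text{for all }n.
\]
By Lemma \ref{basic}, there are internal $\phi_r:X\to[0,1]$ with $\|f-\phi_r\|_1\leq4^{-r}$, such that $\phi_r$ is a nilsequence on each cell of a scale comparable to some $L_{n(r)}$.

We next localise at a point $x_0$. Define
\begin{align*}
m(\phi)&:=\lim_{n\to\infty}\E_u\,\phi(x_0+L_nu),\\
I(\phi)&:=\lim_{n\to\infty}\E_{u,t}\prod_{i=0}^k\phi\bigl(x_0+L_n(u+\gamma_i(t))\bigr).
\end{align*}
For almost every $x_0$ and each $r$, the points $x_0+O(L_{n(r)+1})$ lie in a single cell for $\phi_r$. So by Lemma \ref{tangent} these limits exist for all the functions $\phi_r$ and $|\phi_r-\phi_{r'}|$. Dominated convergence gives
\[
\int I(\phi_r)\dd x_0\leq(k+1)4^{-r},\qquad\int m(|\phi_{r+1}-\phi_r|)\dd x_0\leq2\cdot4^{-r},
\]
and $\int m(\phi_r)\dd x_0\to\int f$. We may therefore fix $x_0$ such that
\begin{equation}\label{point}
I(\phi_r)\to0,\qquad\sum_rm(|\phi_{r+1}-\phi_r|)<\infty,\qquad\lim_rm(\phi_r)>0.
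\end{equation}
Choose $c>0$ and $r$ with
\[
m(\phi_r)^{k+1}\geq3c,\qquad(k+1)\,m(|\phi_{r'}-\phi_r|)\leq c\quad\text{for all }r'>r.
\]

Near $x_0$ write $\phi_r(x_0+x)=F(g(x)\Gamma)$ with $g(0)=1$ and $0\leq F\leq1$. Let $G'$, $H$ and the limit measure $\nu$ be given by Lemma \ref{tangent}, and put $Y:=G'\Gamma/\Gamma$. As in the proof of Szemer\'edi's theorem in \cite{GTreg}, we introduce a weight concentrated near the diagonal. Take $y$ uniformly from $Y$, and $h$ uniformly from a small neighbourhood of the identity in $H$. The law of $h\cdot(y,\dots,y)$ has the form $w\nu$ with $w$ bounded, and all its marginals are Haar measure on $Y$. We have $\int_YF^{k+1}\geq m(\phi_r)^{k+1}\geq3c$. So if the neighbourhood is small enough, then
\begin{equation}\label{weighted}
\int\prod_iF(y_i)\,w\dd\nu\geq2c.
\end{equation}

Now let $r'>r$, and apply Lemma \ref{tangent} to the joint polynomial orbit underlying $\phi_r$ and $\phi_{r'}$. We obtain $\tilde H$, $\tilde Y$ and $\tilde\nu$, together with a function $\tilde F:\tilde Y\to[0,1]$ representing $\phi_{r'}$. By uniqueness of weak limits, the coordinate projection $\pi$ sends $\tilde\nu$ to $\nu$. It therefore maps $\tilde H$ onto $H$ and $\tilde Y$ onto $Y$.

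We claim that every marginal of $(w\circ\pi)\tilde\nu$ is Haar measure on $\tilde Y$. Let $K_i\leq H$ and $\tilde K_i\leq\tilde H$ be the kernels of the $i$th coordinate. Each of $H$ and $\tilde H$ is the semidirect product of this kernel and its diagonal subgroup. Hence $\tilde\nu$, conditioned on its $i$th coordinate being $y$, is the invariant probability measure on $\tilde K_i\cdot(y,\dots,y)$, and likewise for $\nu$. Moreover $\pi(\tilde K_i)=K_i$, because a lift of an element of $K_i$ can be corrected by a diagonal element of $\ker\pi$. So the conditional expectation of $w\circ\pi$ given $y$ equals that of $w$ given $\pi(y)$, which is $1$. This proves the claim.

The claim and \eqref{weighted} give
\[
\|w\|_\infty I(\phi_{r'})\geq\int\prod_i\tilde F(y_i)\,(w\circ\pi)\dd\tilde\nu\geq2c-(k+1)\int_{\tilde Y}|\tilde F-F\circ\pi|\geq c.
\]
Since $w$ does not depend on $r'$, this contradicts \eqref{point}.
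\end{proof}

\appendix

\section{Basic theory of the local nilfactors}\label{app}

A \emph{factor} is a subspace of $L^2(X)$ consisting of all functions measurable with respect to some $\sigma$-algebra. By Fubini's theorem, it contains the average of any bounded internal family of its elements.

\begin{lemma}\label{basic}
The spaces $Z_L$ and $Z_L^W$ are translation-invariant factors, and the projections onto them act cell by cell. Their elements are $L^2$-limits of internal functions which on each cell are, respectively, nilsequences or modulated nilsequences of weight at most $W$. The union of the $Z_L^W$ is dense in $Z_L$. If $L\leq L'$ then $Z_L\supset Z_{L'}$, with equality when $L'/L$ is limited. Every bounded function lies in $Z_L$ for some $L$.
\end{lemma}

\begin{proof}
The spaces are closed, contain the constants, and are stable under conjugation and lattice operations, so they are factors. Let $f$ be bounded and internal. For standard $M$, choose internally on each cell a nearly best $L^2$-approximation to $f$ of the form $M\psi$, with $\psi$ of complexity at most $M$. On each cell these approximations converge to the projection onto $\cN$, by the parallelogram law. By dominated convergence they converge in $L^2(X)$, and the limit is $\E(f|Z_L)$. The same argument works for $Z_L^W$ on enumerating the rational filtrations as well. It follows that $\E(f|Z_L^W)\to\E(f|Z_L)$.

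Modulated nilsequences on a bounded number of adjacent cells can be approximated by a single one, with the same bound on the weight: extend each polynomial and insert continuous cutoffs in $u$. This gives translation invariance, and shows that $Z_L\subset Z_{2L}$. The restriction of a nilsequence to a subcell is a nilsequence, which gives $Z_L\supset Z_{L'}$. Finally, by transfer, an internal bounded function is infinitesimally close in $L^2$ to one that is constant on the cells of some scale.
\end{proof}

The inverse theorem of Green, Tao and Ziegler \cite{GTZ} states that a $1$-bounded function on $\{1,\dots,N\}$ with normalised $U^s$-norm at least $\delta$ has correlation at least $c(s,\delta)>0$ with a nilsequence whose complexity is bounded in terms of $s$ and $\delta$. By a Freiman embedding the same holds on $\{1,\dots,N\}^d$. We need its known continuous analogue, and include the deduction.

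\begin{lemma}\label{GTZ}
For all $d$, $s$ and $\delta>0$ there exists $M$ with the following property. If $f:\R^d\to\C$ is $1$-bounded and measurable, and
\[
\E_{h^0,h^1\in([0,1]^d)^s}\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}f(h_1^{\omega_1}+\dots+h_s^{\omega_s})\geq\delta,
\]
then $|\int_{[0,s]^d}f\psi|\geq1/M$ for some nilsequence $\psi$ of complexity at most $M$.
\end{lemma}

\begin{proof}
The case $s=1$ is trivial, so let $s\geq2$. By approximation we may assume that $f$ is supported in $[0,s]^d$ and is constant on the cubes of a grid of side $1/N$. Fixing $h^1$ gives $|\E_hf(h_1+\dots+h_s)\prod_lb_l(h)|\geq\delta$, where $b_l$ is $1$-bounded and does not depend on $h_l$. Fix the fractional parts of the $Nh_l$, absorb the cutoffs into the $b_l$, and apply \eqref{box} in $(\Z/2^{s+1}N\Z)^d$. This bounds from below the $U^s$-norm of the discrete function underlying $f$. Hence $f$ correlates with $F(g(\lfloor Nx\rfloor)\Gamma)$ for a nilsequence of bounded complexity.

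To remove the integer parts, choose a filtration of bounded weight to which $g$ is adapted, and let $P$ be the group of adapted polynomial maps. Form the nilpotent Lie group $\tilde G=\R^d\ltimes P$, in which $T_vpT_v^{-1}=p(\cdot-v)$. The elements $T_nq$ with $n\in\Z^d$ and $q(\Z^d)\subset\Gamma$ form a lattice $\tilde\Gamma$. The function $\tilde F(T_vp):=F(p(-\lfloor v\rfloor)\Gamma)$ is defined on $\tilde G/\tilde\Gamma$, and for $p(z):=g(-z)$ we have $\tilde F(T_{Nx}p)=F(g(\lfloor Nx\rfloor)\Gamma)$. Multiplying $\tilde F$ by a cutoff in $v$ modulo $\Z^d$ makes it Lipschitz, and alters this function on a set of $x$ of arbitrarily small measure.
\end{proof}

\begin{lemma}\label{norms}
A bounded function $f$ is orthogonal to $Z_L$ if and only if $\|f\|_{U^s(L)}=0$ for all $s$. If $\|f\|_{U^{W+1}(L)}=0$, where $W\geq\kappa$, then $f\perp Z_L^W$. If $f\perp Z_L$ and $Y$ is a translation-invariant factor, then $\E(f|Y)\perp Z_L$.
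\end{lemma}

\begin{proof}
If $\|f\|_{U^s(L)}>0$, then Lemma \ref{GTZ} gives correlation with nilsequences of bounded complexity on a positive proportion of the cubes $x+[0,sL]^d$. So $f$ is not orthogonal to $Z_L$.

Let $s=W+1$ and let $\psi$ be a modulated nilsequence of weight at most $W$, in normal form. The groups $\exp\g^{\kappa+i}$ form a filtration of degree less than $s$ in the usual sense. On the compact space of $s$-dimensional cubes of such a filtered nilmanifold, one vertex is a continuous function of the others; see \cite{HK}. By the Stone--Weierstrass theorem, for limited $x$ and $h_l$ in a unit cube, $\psi(x+h_1+\dots+h_s)$ is a uniform limit of linear combinations of products $b_1\cdots b_s$, with $b_l$ bounded and independent of $h_l$.

Suppose that $\|f\|_{U^s(L)}=0$. By \eqref{box}, for almost every $x$ we then have $\E_h(f\psi)(x+h_1+\dots+h_s)=0$ for every such $\psi$ at scale $L$, where $h_l\in[0,L]^d$. Take $\psi$ supported in a cell and integrate over $x$ near that cell. This gives $f\perp Z_L^W$, and the first two assertions follow.

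For the last, put $f':=\E(f|Y)$. In the integral defining $\|f'\|_{U^s(L)}^{2^s}$ we may replace one copy of $f'$ by $f$, since the other factors lie in $Y$. The Gowers--Cauchy--Schwarz inequality then gives $\|f'\|_{U^s(L)}\leq\|f\|_{U^s(L)}$.
\end{proof}

\end{document}
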